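\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bs}{\backslash}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Isom}{Isom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
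\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Manifolds with almost all lengths in common]
{Non-commensurable hyperbolic manifolds sharing the lengths of almost all closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\geq 2$ we construct an infinite family of closed hyperbolic manifolds, no two commensurable, such that almost every closed geodesic of one member has the same length and holonomy as a closed geodesic of each other member. The proportion of exceptions is exponentially small, and the multiplicities agree up to an arbitrarily small exponential factor. All the members have the same ambient group and trace ring.
\end{abstract}
\maketitle

Vinberg \cite{Vinberg} attached to every hyperbolic lattice an ambient group and a trace ring. These two invariants classify arithmetic lattices up to commensurability, and Mila \cite{Mila} showed that they do not classify the others. The trace ring, however, remembers only the ring that the traces generate. The next candidate for a complete invariant is the list of the eigenvalues themselves, that is, the lengths and holonomies of the closed geodesics.

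Reid asked whether hyperbolic manifolds with the same length spectrum must be commensurable (see \cite[Question~1.1]{FM}). For arithmetic manifolds the answer is yes when $n=2$ \cite{Reid}, when $n=3$ \cite{CHLR}, and more generally when $n\not\equiv 1 \bmod 4$ \cite{PR}. For $n\equiv 1\bmod 4$, Prasad and Rapinchuk \cite{PR} found arithmetic manifolds with different ambient groups whose lengths agree up to rational multiples. Much less is known about nonarithmetic manifolds. The closest earlier result that we know is due to Futer and Millichap \cite{FM}: for every large $L$ they built a pair of non-commensurable $3$-manifolds, of volume comparable to $L$, whose complex length spectra agree up to length $L$. For each such pair this concerns finitely many geodesics. Spectra that agree outside a set of small density were studied by Kelmer \cite{Kelmer}, in connection with isospectrality.

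We prove that a fixed pair of non-commensurable closed manifolds can share the lengths and holonomies of a set of closed geodesics of density one. Theorem~\ref{th:main} gives an infinite family with this property in every dimension $n\geq2$. The exceptional geodesics are exponentially rare, and outside of them the multiplicities of a length $\ell$ agree up to a factor $e^{\eta\ell}$, where $\eta>0$ is prescribed in advance. Thus the ambient group, the trace ring and the eigenvalues of almost all elements together do not determine the commensurability class. In dimensions $2$ and $3$ this is impossible for arithmetic manifolds (Remark~\ref{rem:arith}). We make no claim about the exceptional geodesics, so Reid's question itself is not settled here.

The manifolds are doubles of pieces of arithmetic manifolds, as in the work of Agol \cite{Agol}, Belolipetsky and Thomson \cite{BT} and Mila \cite{Mila}. We cut along a hypersurface of the kind used by Millson \cite{Millson}, and arrange the pieces in long chains, as Raimbault did \cite{Raimbault}. The main task is to conjugate almost every element of one lattice into a thin subgroup common to all of them. Traces of thin groups and semigroups in $\mathrm{SL}_2(\Z)$ were studied by Bourgain and Kontorovich \cite{BK} and by Kontorovich and Zhang \cite{KZ}; the latter obtain a density one theorem in the presence of parabolic elements. Our groups have no parabolic elements. We move between geodesics of equal length using Hecke correspondences, an idea which goes back to Linnik \cite{Linnik}, and show that different primes give nearly independent chances of landing in the thin subgroup.

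Section~\ref{sec:background} collects the results that we quote. Section~\ref{sec:manifolds} constructs the manifolds and reduces the theorem to Proposition~\ref{pr:conj}, which is proved in Sections~\ref{sec:gap} and~\ref{sec:hecke}.

\section{Background}\label{sec:background}

\subsection{}\label{ss:vinberg}
Fix $n\geq 2$. Let $K=\Q(\sqrt5)$, let $\calO$ be its ring of integers, and let
\[
 f=-\sqrt5\,x_0^2+x_1^2+\dots+x_n^2,
\]
with bilinear form $\la\cdot,\cdot\ra$. The Galois conjugate of $f$ is positive definite. We view $\Hy^n$ as one sheet of $\{f=-1\}$, so that $G=\SO_f(\R)^\circ$ is its group of orientation-preserving isometries.

For a lattice $\Gamma\subset G\cap\SO_f(K)$, the numbers $\tr\Ad(\gamma)\in K$ are unbounded while their conjugates are bounded. Hence the trace field of $\Gamma$ is $K$, and its ambient group is $\mathbf{PO}_f$. Its trace ring is the $\calO$-algebra generated by these numbers (see \cite{Vinberg,Mila}). If this ring is larger than $\calO$, then $\Gamma$ is nonarithmetic, and its commensurator in $\Isom(\Hy^n)$ is a lattice \cite{Margulis}.

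\subsection{}\label{ss:geodesics}
Fix a point $o\in\Hy^n$ with stabilizer $G_o$, and write $|g|=d(o,go)$. Let $a_t$ be the translation by $t$ along a geodesic through $o$, running from $\xi_-$ to $\xi_+$. We identify its centralizer in $G_o$ with $\SO_{n-1}$.

Let $M=\Gamma\bs\Hy^n$ be a closed manifold, with $\Gamma\subset G$. A \emph{closed geodesic} $c$ of $M$ is a non-trivial conjugacy class of $\Gamma$. Its elements are conjugate in $G$ to some $a_{\ell(c)}\omega$, where $\ell(c)>0$ is the length and $\omega\in\SO_{n-1}$ is the holonomy. We call this conjugacy class of $G$ the \emph{complex length} of $c$. If $M'$ is any closed manifold, $\mult_{M'}(c)$ denotes the number of closed geodesics of $M'$ with the same complex length as $c$.

By the prime geodesic theorem, $M$ has about $e^{(n-1)L}/((n-1)L)$ closed geodesics of length at most $L$. We call a set of closed geodesics \emph{negligible} if, for some $\delta>0$, it has $O(e^{(n-1-\delta)L})$ elements of length at most $L$. Kifer's large deviation theorem \cite{Kifer} implies the following. If $\varphi$ is a continuous function on $M$ whose mean is less than $\varepsilon$, then the set of $c$ with $\int_c\varphi\geq\varepsilon\,\ell(c)$ is negligible.

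\subsection{}\label{ss:hecke}
From now on, $C$ denotes a constant depending only on $n$, whose value may change from line to line.

Let $G_K\subset G$ be the image of $\Spin_f(K)$. For a positive integer $N$, let $\Lambda(N)$ consist of the $g\in G_K$ such that $g-1$ has entries in $N\calO$. This is a cocompact arithmetic lattice, and it is torsion-free when $N$ has a large prime factor, as it always will.

Let $p\nmid 10N$ be a rational prime inert in $K$. The image $\calK_p$ of $\Spin_f(\calO_p)$ has index $4$ in $\mathrm{O}_f(\calO_p)$, and it contains every $p$-integral element of $G_K$. The unimodular lattice $\mathcal V=\calO_p^{n+1}$ contains a hyperbolic pair $e_+,e_-$. Let $b_p$ multiply $e_\pm$ by $p^{\pm2}$ and fix their orthogonal complement. Put
\[
 T_p(N)=\{g\in G_K\cap \calK_pb_p\calK_p \mid g-1\text{ has entries in }N\calO[1/p]\}.
\]
By strong approximation, $\Lambda(N)$ is dense in any finite product of the groups $\calK_p$, and $\Lambda(N)\bs T_p(N)$ is in bijection with $\calK_p\bs\calK_pb_p\calK_p$. Let $D_p\leq p^C$ be the cardinality of this set. The Hecke operator on $L^2(\Lambda(N)\bs G)$ is
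\[
 \calT_pF(x)=\frac1{D_p}\sum_{g\in\Lambda(N)\bs T_p(N)}F(gx).
\]
We use property $(\tau)$ \cite{BS,Clozel,COU} in a form that is uniform in the level and in the place (see \cite[Prop.~6.7]{EMV}). It provides $\kappa>0$, depending only on $n$, such that for all $N$:
\begin{itemize}
\item[($\tau_1$)] the first non-zero Laplace eigenvalue of $\Lambda(N)\bs\Hy^n$ is at least $\kappa$;
\item[($\tau_2$)] for $p\geq C$, the norm of $\calT_p$ on functions of mean zero is at most $p^{-\kappa}$.
\end{itemize}

\subsection{}\label{ss:orbits}
The cosets $\calK_pg$ above correspond to the lattices $g^{-1}\mathcal V$, which we call \emph{neighbours}. They are the lattices
\[
 p^{-2}\calO_p\,e+\{x\in \mathcal V\mid \la x,e\ra\equiv0\bmod p^2\}
\]
with $e\in\mathcal V$ primitive and isotropic. Such a lattice depends only on the line spanned by $e$ modulo $p^2$.

By Witt's theorem over $\calO/p^2$ \cite{Kneser}, the orthogonal group has at most seven orbits on pairs of these lines. Indeed, two lines that are distinct modulo $p$ are classified by $\la e,e'\ra$ up to units, which gives three cases. Otherwise $e'=e+py$, where $y$ lies in $e^\perp/e$ over the residue field, and there are at most four classes of $y$ under isometries and scalars. Therefore $\calK_p$ has at most $28$ orbits on pairs of neighbours.

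\subsection{}\label{ss:decay}
For a vector $\phi$ in a unitary representation $\pi$ of $G$, put $\|\phi\|_s=\|(1+\Upsilon)^s\phi\|$, where $\Upsilon\geq0$ is the Casimir operator of $G_o$. Suppose that the Laplacian on the $G_o$-fixed vectors of $\pi$ has spectrum in $[\kappa_1,\infty)$, with $\kappa_1>0$. Then
\[
 |\la\phi,\pi(a_t)\psi\ra|\ll e^{-\kappa_2t}\|\phi\|_s\|\psi\|_s\qquad(t\geq0),
\]
where $\kappa_2>0$, $s$ and the implied constant depend only on $n$ and $\kappa_1$. See \cite{CHH} and \cite[Th.~3.4]{KM}; the family of all such $\pi$ is isolated from the trivial representation.

\section{The manifolds}\label{sec:manifolds}

Our main result is the following.

\begin{theorem}\label{th:main}
Let $n\geq2$ and $\eta>0$. There is an infinite family $\mathcal M$ of pairwise non-commensurable closed orientable hyperbolic $n$-manifolds, all with ambient group $\mathbf{PO}_f$ and trace ring $\calO[1/13]$, with the following properties.
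\begin{itemize}
\item[(a)] For each $M\in\mathcal M$, every closed geodesic of $M$ outside a negligible set has a complex length that occurs in all members of $\mathcal M$.
\item[(b)] For all $M,M'\in\mathcal M$, every closed geodesic $c$ of $M$ outside a negligible set satisfies
\[
 e^{-\eta\ell(c)}\leq\frac{\mult_{M'}(c)}{\mult_M(c)}\leq e^{\eta\ell(c)}.
\]
\end{itemize}
\end{theorem}

We first describe the building block. Let $v=(0,2,3,0,\dots,0)$. Then $f(v)=13$, which is prime in $\calO$. Let $P$ be the hyperplane $v^\perp$ and $r$ the reflection in $P$. The matrix $13r$ is integral, and $r$ normalizes $G_K$.

Let $q$ be a large prime and put $\Lambda=\Lambda(q)$. We call the $\Lambda$-translates of $P$ \emph{walls}, and the components of their complement \emph{chambers}. For $\lambda\in\Lambda$, the number $\la v,\lambda v\ra-13$ lies in $q\calO$. By the Cauchy--Schwarz inequality for the conjugate form, its conjugate has absolute value at most $26$, and vanishes only if $\lambda v=v$. So either $\lambda v=v$ or $|\la v,\lambda v\ra-13|\geq q^2/26$. It follows that the walls are $\Lambda$-invariantly co-oriented, and that distinct walls are at distance at least $2w$, where $w\to\infty$ as $q\to\infty$.

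Let $\Omega$ be the chamber adjacent to $P$ on its positive side, and let $H\subset\Lambda$ be its stabilizer. Then $W=H\bs\overline\Omega$ is a compact manifold with totally geodesic boundary.

\begin{lemma}\label{le:dense}
If $q$ is large, then $\Lambda(N)$ is transitive on chambers for every multiple $N$ of $q$. In particular, $\Lambda=\Lambda(N)H$.
\end{lemma}

\begin{proof}
Otherwise the walls disconnect $\Lambda(N)\bs\Hy^n$, and some component $X$ of their complement has at most half the volume. Let $F$ be the minimum of $1$ and the distance to the walls on $X$, and zero elsewhere. The collars of width $w$ are disjoint, so the part of $X$ where $F<1$ has volume at most $\vol(X)/w$. Hence
\begin{equation}\label{eq:rayleigh}
 \int|\nabla F|^2\leq\frac1{w-1}\int F^2 .
\end{equation}
Subtracting the mean of $F$ reduces $\int F^2$ by at most half. Thus ($\tau_1$) gives $\kappa\leq2/(w-1)$, which is false for large $q$.
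\end{proof}

The next statement is the core of the paper.

\begin{proposition}\label{pr:conj}
Let $\alpha>0$ be small in terms of $n$, let $q$ be large in terms of $n$ and $\alpha$, and let $L$ be large in terms of $n$, $\alpha$ and $q$. Put $R=\alpha^3L$. Let $\beta\in G_K$ satisfy $|\beta|\leq R$, and suppose that $13^k\beta^{\pm1}$ are integral for some $k$ with $13^k\leq e^R$.

Consider the $\gamma\in\Lambda\beta$ whose translation length lies in $[L/2,L]$ and whose axis passes within $R/2$ of $o$. With at most $e^{(n-1-\alpha^2/3)L}$ exceptions, they satisfy
\[
 g\gamma g^{-1}\in H\beta
\]
for some inert prime $p\leq2e^{\alpha L}$ and some $g\in T_p(q)$ with $|g|\leq2R$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}, assuming Proposition~\ref{pr:conj}]
Choose $\alpha$ small in terms of $n$ and $\eta$, and then choose $q$ large.

\emph{Construction.} By Lemma~\ref{le:dense}, the walls project to a non-separating hypersurface of $\Lambda\bs\Hy^n$, and $W$ is obtained by cutting along it. Choose $\tau\in\Lambda$ such that $\tau^{-1}\Omega$ is the other chamber adjacent to $P$. Then $\Lambda$ is an HNN extension of $H$ with stable letter $\tau$.

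Let $W_m$ be a chain of $m$ consecutive copies of $W$ in the infinite cyclic cover dual to the hypersurface. Its universal cover is a convex set $\Omega_m\supset\Omega$ bounded by walls, one of which is $P$. Its fundamental group $H_m\subset\Lambda$ contains $\tau^jH\tau^{-j}$ for $0\leq j<m$.

Let $M_m=\Gamma_m\bs\Hy^n$ be the double of $W_m$. The reflections in the faces of $\Omega_m$ generate a tiling of $\Hy^n$ whose dual graph is a tree. An element $\gamma\in\Gamma_m$ that moves $\Omega_m$ by $k$ steps in this tree can be written
\begin{equation}\label{eq:word}
 \gamma=r_1\cdots r_kh ,
\end{equation}
where $k$ is even, $h\in H_m$, and the $r_i$ are reflections in faces of $\Omega_m$. The $r_i$ are $\Lambda$-conjugates of $r$, so $\Gamma_m$ has entries in $\calO[1/13]$. Every $\Gamma_m$ contains the group
\[
 \Delta=\la H,\,rHr\ra .
\]

\emph{The trace ring.} By Lemma~\ref{le:dense} and strong approximation, $H$ surjects onto the spinor kernel of $\SO_f(\calO/13)$. This group acts irreducibly, so there is $h\in H$ with $\la v,hv\ra\not\equiv0\bmod13$. The element $\gamma=rhrh^{-1}\in\Delta$ has eigenvalues $x,x^{-1},1,\dots,1$, where
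\[
 x+x^{-1}=\frac{4\la v,hv\ra^2}{169}-2
\]
is not integral at $13$. Now $\tr\Ad(\gamma^j)$ differs from $(n-1)(x^j+x^{-j})$ by an integer, so it is not integral for large $j$. By~\ref{ss:vinberg}, each $\Gamma_m$ is nonarithmetic, with ambient group $\mathbf{PO}_f$ and trace ring $\calO[1/13]$.

\emph{Commensurability.} Suppose that infinitely many $\Gamma_m$ are commensurable. Then they lie in conjugates of a single cocompact nonarithmetic lattice $\widehat\Gamma$, which is its own commensurator.

Only finitely many conjugates $g\widehat\Gamma g^{-1}$ contain $H$. Indeed, we may take $g$ in a compact set. This leaves finitely many possibilities for the images of a finite generating set of $H$ under $h\mapsto g^{-1}hg$. These images determine $g$, because the limit set of $H$ contains the boundaries of two disjoint walls, so that $H$ has trivial centralizer.

We may therefore assume that $\widehat\Gamma$ contains infinitely many $\Gamma_m$, and hence $\tau^jH\tau^{-j}$ for all $j\geq0$. Two of the groups $\tau^{-j}\widehat\Gamma\tau^j$ must then coincide. So a positive power of $\tau$ normalizes $\widehat\Gamma$, and thus belongs to it. This power and the groups $\tau^jH\tau^{-j}$ generate a subgroup of finite index in $\Lambda$, contradicting the nonarithmeticity of $\widehat\Gamma$. Each commensurability class therefore contains only finitely many $M_m$.

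\emph{Proof of (a).} By Lemma~\ref{le:dense} there is a finite set $\calF\subset H$ with $\Lambda=\Lambda(169q)\calF$. Since $r\Lambda(169q)r\subset\Lambda$, we have $\Lambda r\Lambda=\Lambda r\calF$. By induction, the element \eqref{eq:word} lies in $\Lambda(r\calF)^k$. As $k$ is even, $(r\calF)^k\subset\Delta$.

Choose $\varepsilon>0$ so small that, for large $L$, the union of the sets $(r\calF)^k$ over even $k\leq\varepsilon L$ has at most $e^R$ elements, all satisfying the hypotheses on $\beta$ in Proposition~\ref{pr:conj}. This choice does not depend on $m$. Let $\mathcal M$ be an infinite set of pairwise non-commensurable $M_m$ with $m>1/\varepsilon$, and fix $M=M_m\in\mathcal M$.

Let $\varphi\colon M\to[0,1]$ be continuous, equal to $1$ within distance $1$ of $\partial W_m$, and zero beyond distance $2$. Its mean is at most $1/m$. A closed geodesic $c$ crosses $\partial W_m$ at most $\frac12\int_c\varphi$ times. By~\ref{ss:geodesics}, outside a negligible set it crosses at most $\varepsilon\ell(c)/2$ times.

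Let $c$ be such a geodesic, with $\ell(c)\in[L/2,L]$ and $L$ large. Represent it by an element $\gamma$ whose axis meets a fixed compact fundamental domain. Then \eqref{eq:word} holds with $k\leq\varepsilon L/2+O(1)\leq\varepsilon L$. So $\gamma\in\Lambda\beta$ for one of the elements $\beta\in\Delta$ above. By Proposition~\ref{pr:conj}, apart from at most
\[
 e^Re^{(n-1-\alpha^2/3)L}\leq e^{(n-1-\alpha^2/4)L}
\]
exceptions, $\gamma$ has a conjugate $g\gamma g^{-1}$ in $H\beta\subset\Delta$. The group $\Delta$ is contained in every $\Gamma_{m'}$, and only $O(e^{(n-1)L/2})$ geodesics are shorter than $L/2$. This proves (a).

\emph{Proof of (b).} Let $M'=M_{m'}$. We have just defined a map $[\gamma]\mapsto[g\gamma g^{-1}]$ to the closed geodesics of $M'$, which preserves complex length. It is defined on the geodesics of $M$ of length at most $L$, outside a set $\mathcal B$ of size $O(e^{(n-1-\delta)L})$ for some $\delta>0$.

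There are at most $e^{C\alpha L}$ possibilities for $g$. The axis of $g\gamma g^{-1}$ passes within $3R$ of $o$, and a conjugacy class of $\Gamma_{m'}$ of length at most $L$ has $O(Le^{3(n-1)R})$ elements with this property. So for large $L$ the fibres of the map have size at most $e^{C\alpha L}\leq e^{\eta L/4}$.

If at least half of the geodesics of $M$ with the complex length of $c$ lie outside $\mathcal B$, it follows that
\[
 \mult_{M'}(c)\geq\tfrac12e^{-\eta L/4}\mult_M(c)\geq e^{-\eta\ell(c)}\mult_M(c).
\]
At most $2|\mathcal B|$ geodesics fail this condition. Finally, consider the $c$ with $\ell(c)\in[L/2,L]$ and $\mult_M(c)<e^{-\eta\ell(c)}\mult_{M'}(c)$. Their number is at most $e^{-\eta L/2}$ times the number of closed geodesics of $M'$ of length at most $L$. This proves (b).
\end{proof}

\begin{remark}\label{rem:arith}
Suppose that two closed \emph{arithmetic} manifolds of dimension $2$ or $3$ each realize the complex lengths of a density one set of closed geodesics of the other. Then they are commensurable, by the argument of \cite{Reid} combined with the Chebotarev theorem for closed geodesics \cite{PP}.

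Indeed, reduction modulo a totally split prime shows that a positive proportion of the squared traces lie outside any given proper subfield of the invariant trace field. So the two fields agree. If one quaternion algebra splits at a finite place, a positive proportion of the elements are regular and split there, so the other algebra splits there too. Hence the algebras agree as well.
\end{remark}

\section{The spectral gap}\label{sec:gap}

In this section we show that the flow $a_t$ is very close to an operator of rank one on fibre products of Hecke translates of $H\bs G$. Haar measure is normalized so that $\Lambda\bs G$ has volume $1$. Implied constants may depend on $n$ and $q$, but the exponents $\kappa_i$ and $s$ depend only on $n$.

Write $T_p=T_p(q)$, and also put $T_1=\Lambda$ and $D_1=1$. Let $S$ be either $\{1\}$ or a set of at most two inert primes not dividing $10q$. The group $\Lambda$ acts on the right on $\prod_{p\in S}H\bs T_p$. Define
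\[
 \widehat Y_S=\Bigl(\prod_{p\in S}H\bs T_p\Bigr)\times G\Big/\bigl((\bx\lambda,x)\sim(\bx,\lambda x)\bigr),
 \qquad Y_S=\widehat Y_S/G_o .
\]
Thus $Y_S$ is a covering of $\Lambda\bs\Hy^n$, possibly disconnected. For each $p\in S$ it also covers $Y_{\{1\}}=H\bs\Hy^n$, by the map $((Hg_p)_p,y)\mapsto Hg_py$.

The \emph{core} of $Y_S$ is the set where $g_py\in\Omega$ for all $p\in S$. We write $\one$ for its indicator function, lifted to $\widehat Y_S$.

Replacing $H$ by $\Lambda$ in the definition of $Y_S$ gives a closed manifold $\overline Y_S$, of degree $D=\prod_{p\in S}D_p$ over $\Lambda\bs\Hy^n$. It is connected by strong approximation. It is covered by some $\Lambda(N)\bs\Hy^n$, so ($\tau_1$) applies to it. Since $\Lambda$ is transitive on chambers with stabilizer $H$, the core maps isometrically onto the complement of a finite union of hypersurfaces in $\overline Y_S$. In particular $\|\one\|_s^2=D$.

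\begin{lemma}\label{le:gap}
There is $\kappa_1>0$ such that the spectrum of the Laplacian of $Y_S$ in $[0,\kappa_1)$ is empty or consists of one simple eigenvalue.
\end{lemma}

\begin{proof}
Let $\rho_p$ be the signed distance from $g_py$ to $\partial\Omega$, taken positive outside $\Omega$. The set $\{\rho_p>-1\}$ is a disjoint union of products of a hypersurface with $(-1,\infty)$. The volume density on it is $\cosh^{n-1}\rho_p$, which is comparable to $e^{(n-1)\rho_p}$. For compactly supported $F$, integration by parts gives
\[
 \int_{-1}^\infty F^2e^{(n-1)\rho}\,d\rho\leq4\int_{-1}^\infty (F')^2e^{(n-1)\rho}\,d\rho .
\]
Hence, for $F\in C_c^\infty(Y_S)$ and $p\in S$,
\begin{equation}\label{eq:hardy}
 \int_{\rho_p>-1}F^2\leq C\int|\nabla F|^2 .
\end{equation}

Let $\chi=\prod_{p\in S}\min(1,\max(0,-\rho_p))$. Then $\chi F$ defines a Lipschitz function on $\overline Y_S$. By \eqref{eq:hardy}, both $\|(1-\chi)F\|$ and $\|\nabla(\chi F)\|$ are at most $C\|\nabla F\|$. If $\int\chi F=0$, then ($\tau_1$) gives $\|\chi F\|\leq C\|\nabla F\|$ as well. Thus $\|F\|\leq C\|\nabla F\|$ on a subspace of codimension one, and the min-max principle proves the lemma.
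\end{proof}

We shrink $\kappa_1$ so that $\kappa_1\leq\min(\kappa,9/100)$. An eigenvalue below $\kappa_1$ then has the form $\vartheta(n-1-\vartheta)$ with $0\leq\vartheta<1/10$.

The test function in \eqref{eq:rayleigh} shows that, for large $q$, the manifold $H\bs\Hy^n$ has such an eigenvalue, and that it is at most $1/(w-1)$. We denote its parameter by $\theta$. Thus $\theta\to0$ as $q\to\infty$, and $\theta>0$ because the volume is infinite. The corresponding eigenfunction is positive and lifts to every $Y_S$ with $S\neq\emptyset$. So on these manifolds $\vartheta\geq\theta$.

For real functions $\phi,\psi\in L^2(\widehat Y_S)$, write
\[
 [\phi,\psi]_t=\int_{\widehat Y_S}\phi(y)\,\psi(ya_t)\,dy .
\]
Let $A_t\subset\Lambda\bs G$ be the set of $x$ for which $xo$ and $xa_to$ lie in the same chamber, and let $\Pi(t)$ be its measure.

\begin{lemma}\label{le:rankone}
There are $\kappa_2>0$ and $s$ such that, for all $S$ and all $t\geq1$,
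\[
 \bigl|[\phi,\psi]_t[\one,\one]_t-[\phi,\one]_t[\one,\psi]_t\bigr|\ll De^{-\kappa_2t}\|\phi\|_s\|\psi\|_s .
\]
If $q$ is large, then moreover $\Pi(t)\gg e^{-\theta t}$ for large $t$.
\end{lemma}

\begin{proof}
For the first assertion it suffices to find linear forms $A$ and $B$, bounded with respect to $\|\cdot\|_s$, and a number $\vartheta\geq0$, such that for all $\phi$ and $\psi$
\begin{equation}\label{eq:AB}
 [\phi,\psi]_t=e^{-\vartheta t}A(\phi)B(\psi)+O\bigl(e^{-\kappa_2t}\|\phi\|_s\|\psi\|_s\bigr).
\end{equation}
The eigenfunction of Lemma~\ref{le:gap}, if it exists, generates an irreducible subrepresentation $\pi$ of $L^2(\widehat Y_S)$. By~\ref{ss:decay}, the orthogonal complement of $\pi$ contributes only to the error term. If $S=\emptyset$, then $\pi$ is trivial and we are done.

Otherwise $\pi$ is the spherical complementary series with parameter $\vartheta\in[\theta,1/10]$. It is realized on functions on the sphere $\partial\Hy^n$, with
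\[
 (\pi(g)\psi)(\xi)=|(g^{-1})'(\xi)|^{\vartheta}\,\psi(g^{-1}\xi),
 \qquad \la\phi,\psi\ra=\int (J\phi)\,\psi .
\]
Here $J$ multiplies spherical harmonics of degree $j$ by $\Gamma(j+n-1-\vartheta)/\Gamma(j+\vartheta)$. This is comparable to $(1+j)^{n-1-2\vartheta}$, uniformly in our range of $\vartheta$. So $\|J\phi\|_\infty+\|\phi\|_{C^1}\ll\|\phi\|_s$ once $s$ is large in terms of $n$.

If $\zeta$ is the angle between $\xi$ and $\xi_+$, then
\[
 |a_{-t}'(\xi)|=\bigl(e^t\sin^2\tfrac\zeta2+e^{-t}\cos^2\tfrac\zeta2\bigr)^{-1}\leq e^{-t}\sin^{-2}\tfrac\zeta2 .
\]
For $\zeta\geq e^{-t/2}$ the two sides agree up to a factor $1+O(e^{-t})$, and $a_{-t}\xi$ is within $O(e^{-t/2})$ of $\xi_-$. The integral of $\sin^{-2\vartheta}(\zeta/2)$ over the cap $\zeta<e^{-t/2}$ is $O(e^{-t/4})$. Therefore
\[
 \la\phi,\pi(a_t)\psi\ra=e^{-\vartheta t}\,\psi(\xi_-)\int (J\phi)\sin^{-2\vartheta}\tfrac\zeta2+O\bigl(e^{-t/4}\|\phi\|_s\|\psi\|_s\bigr).
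\]
This gives \eqref{eq:AB}, after decreasing $\kappa_2$ to at most $1/4$.

For the second assertion, note that $\Pi(t)=[\one,\one]_t$ when $S=\{1\}$. The projection of $\one$ to $\pi$ is a non-zero $G_o$-fixed vector, hence a non-zero constant in the model above. Since $|a'_{-t}|\geq e^{-t}$, it contributes $\gg e^{-\theta t}$. The remainder is $O(e^{-\kappa_2t})$, and $\theta<\kappa_2$ for large $q$.
\end{proof}

\section{The Hecke conjugates}\label{sec:hecke}

We now prove Proposition~\ref{pr:conj} by a second moment argument. Take $q$ so large that $\theta\leq\alpha^4$, and put
\[
 Q=e^{\alpha L},\qquad\sigma=e^{-\alpha^2L},\qquad R=\alpha^3L .
\]
We take $\alpha$ so small that, for each of the finitely many constants $C$ below,
\begin{equation}\label{eq:scales}
 e^{CR}\leq\sigma^{-1/10},\qquad \sigma^{-C}\leq Q^{\min(\kappa,1)/10},\qquad Q^C\leq e^{\kappa_2L/10}.
\end{equation}
As $L$ is large, powers of $L$ and constants depending on $q$ can be absorbed into $e^{CR}$. Let $\calP$ be the set of inert primes in $[Q,2Q]$, so that $|\calP|\geq Q^{1/2}$.

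Put $N=13^{2k}q$ and $V=[\Lambda:\Lambda(N)]\leq e^{CR}$. For $p\in\calP$ we have $\beta\in\calK_p$, and therefore
\begin{equation}\label{eq:beta}
 \beta\,T_p(N)\,\beta^{-1}\subset T_p .
\end{equation}

Give $G$ a left-invariant Riemannian metric for which $g\mapsto go$ is $1$-Lipschitz, and let $U_\sigma$ be the ball of radius $\sigma$ about $1$. Choose a smooth $u\colon G\to[0,1]$, equal to $1$ on $U_\sigma$ and supported in $U_{2\sigma}$, with $\|u\|_s\leq\sigma^{-C}$. Its integral $u_0$ is comparable to $\sigma^{\dim G}$.

Fix for the moment parameters
\begin{equation}\label{eq:params}
 z\in G\text{ with }|z|\leq R,\qquad t\in[L/3,2L],\qquad\omega\in\SO_{n-1}.
\end{equation}
Let $\calG_p=\{g\in T_p(N)\mid |gz|\leq R\}$. Each coset of $\Lambda(N)$ contains at most $e^{CR}$ of its elements. For $\gamma\in\Lambda\beta$, define
\begin{align*}
 \nu(\gamma)&=\int_G u(z^{-1}x)\,u(z^{-1}\gamma^{-1}xa_t\omega)\,dx,\\
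 X_p(\gamma)&=\#\{g\in\calG_p\mid g\gamma g^{-1}\in H\beta\}.
\end{align*}
The weight $\nu$ picks out elements that resemble $za_t\omega z^{-1}$. The next lemma says that the $X_p$ are almost uncorrelated with respect to it.

\begin{lemma}\label{le:moments}
There is $\mu\geq e^{-CR}$ such that, uniformly in the parameters \eqref{eq:params}:
\begin{itemize}
\item[(a)] for every $S\subset\calP$ with $|S|\leq2$,
\[
 \sum_{\gamma\in\Lambda\beta}\nu(\gamma)\prod_{p\in S}X_p(\gamma)=u_0^2\,\mu^{|S|}\bigl(1+O(\sigma^{1/2})\bigr);
\]
\item[(b)] for every $p\in\calP$, we have $\sum_{\gamma\in\Lambda\beta}\nu(\gamma)X_p(\gamma)^2\leq e^{CR}u_0^2$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{pr:conj}, assuming Lemma~\ref{le:moments}]
Let $\mathcal E$ be the set of exceptions in the proposition. All the $X_p$ vanish on $\mathcal E$. Expanding the square and using the lemma, we obtain
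\begin{equation}\label{eq:variance}
\begin{split}
 \sum_{\gamma\in\mathcal E}\nu(\gamma)
 &\leq\sum_{\gamma\in\Lambda\beta}\nu(\gamma)\Bigl(1-\frac1{\mu|\calP|}\sum_{p\in\calP}X_p(\gamma)\Bigr)^2\\
 &\ll u_0^2\Bigl(\sigma^{1/2}+\frac{e^{CR}}{|\calP|}\Bigr)\ll u_0^2\sigma^{1/2}.
\end{split}
\end{equation}

We now integrate over the parameters \eqref{eq:params}, whose total volume is at most $e^{CR}$. Let $\gamma\in\mathcal E$, and write $\gamma=z_1bz_1^{-1}$ with $b=a_{t_1}\omega_1$ and $|z_1|\leq R/2+1$. The substitution $x=z_1y$ gives
\[
 \nu(\gamma)=\int_Gu(z^{-1}z_1\cdot y)\;u(z^{-1}z_1\cdot b^{-1}yb\cdot b^{-1}a_t\omega)\,dy .
\]
If $z^{-1}z_1$ and $b^{-1}a_t\omega$ both lie in $U_{\sigma/3}$, then
\[
 \nu(\gamma)\geq\vol\bigl(U_{\sigma/3}\cap bU_{\sigma/3}b^{-1}\bigr)\gg u_0e^{-(n-1)L}.
\]
The frame $z_1$ can be rotated about the axis of $\gamma$ and moved along a unit segment of it. So the triples $(z_1,t_1,\omega_1)$ fill a submanifold of codimension $\dim G$ in the parameter space, and the lower bound holds on a set of parameters of volume $\gg\sigma^{\dim G}\gg u_0$. Integrating \eqref{eq:variance} therefore gives
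\[
 |\mathcal E|\leq e^{CR}\sigma^{1/2}e^{(n-1)L}\leq\sigma^{1/3}e^{(n-1)L},
\]
as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:moments}(a)]
We drop the index $t$ from the brackets.

\emph{Step 1: unfolding.} Define functions on $G$ by $u_1(x)=u(z^{-1}x)$ and $u_2(x)=u(z^{-1}\beta^{-1}x\omega)$. For $\mathbf g=(g_p)\in\prod_{p\in S}\calG_p$, put
\[
 \bx=(Hg_p)_p,\qquad \bx'=(H\beta g_p\beta^{-1})_p .
\]
Both lie in $\prod_pH\bs T_p$, by \eqref{eq:beta}. Let $\phi_{\mathbf g}$ and $\psi_{\mathbf g}$ be the push-forwards of $u_1$ and $u_2$ to $\widehat Y_S$, under $x\mapsto(\bx,x)$ and $x\mapsto(\bx',x)$ respectively. The supports of $u_1$ and $u_2$ inject into $\Lambda\bs G$, so $\|\phi_{\mathbf g}\|_s$ and $\|\psi_{\mathbf g}\|_s$ are at most $\sigma^{-C}$. Unfolding gives
\[
 [\phi_{\mathbf g},\psi_{\mathbf g}]=\sum_{\lambda\in\Lambda,\ \bx\lambda=\bx'}\int_Gu_1(x)\,u_2(\lambda^{-1}xa_t)\,dx=\sum_{\bx\lambda=\bx'}\nu(\lambda\beta).
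\]
The condition $\bx\lambda=\bx'$ says exactly that $g_p\lambda\beta g_p^{-1}\in H\beta$ for all $p\in S$. So the left side of (a) is
\[
 E_S=\sum_{\mathbf g}[\phi_{\mathbf g},\psi_{\mathbf g}] .
\]
In the same way,
\begin{align*}
 [\phi_{\mathbf g},\one]&=\int_G u(x)\prod_{p\in S}1_\Omega(g_pzxa_to)\,dx,\\
 [\one,\psi_{\mathbf g}]&=\int_G u(y)\prod_{p\in S}1_\Omega(\beta g_pzya_{-t}o)\,dy .
\end{align*}
We sum Lemma~\ref{le:rankone} over the at most $Q^C$ values of $\mathbf g$, and obtain
\begin{equation}\label{eq:key}
 [\one,\one]\,E_S=\iint u(x)u(y)\prod_{p\in S}Z_p(x,y)\,dx\,dy+O\bigl(Q^Ce^{-\kappa_2t}\bigr),
\end{equation}
where
\[
 Z_p(x,y)=\#\{g\in\calG_p\mid gzxa_to\in\Omega,\ \beta gzya_{-t}o\in\Omega\}.
\]

The primes are now separated on the right side of \eqref{eq:key}. They also separate in $[\one,\one]$. Indeed, by the description of the core and by ($\tau_2$),
\begin{equation}\label{eq:oneone}
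 [\one,\one]=D\int_{\Lambda\bs G}\prod_{p\in S}\calT_p1_{A_t}=D\bigl(\Pi(t)^{|S|}+O(Q^{-\kappa})\bigr).
\end{equation}
Here $e^{-R}\leq\Pi(t)\leq1$, by Lemma~\ref{le:rankone}. It remains to show that $Z_p/D_p$ is close to a constant that is not too small.

\emph{Step 2: a continuous model for $Z_p$.} For $y\in U_{4\sigma}$ and $|R'-R|\leq2\sigma$, let
\[
 B(y,R')=\{g\in G\mid |g|\leq R',\ ga_to\in\Omega,\ \beta gya_{-t}o\in\Omega\},
\]
and put $I=\vol B(1,R)$. We claim that
\begin{equation}\label{eq:stable}
 |\vol B(y,R')-I|\leq\sigma e^{CR}.
\end{equation}

First, for any point $o_1\in\Hy^n$ and any $0<\varepsilon\leq1$,
\begin{equation}\label{eq:wall}
 \vol\{g\mid |g|\leq3R,\ go_1\text{ is within }\varepsilon\text{ of a wall}\}\leq\varepsilon e^{CR}.
\end{equation}
This holds because the second condition defines a subset of $\Lambda\bs G$ of measure $O(\varepsilon)$, and the ball $|g|\leq3R$ covers $\Lambda\bs G$ at most $e^{CR}$ times.

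Now write $y=b_+b_-$, where $b_\pm$ fixes $\xi_\pm$ and is within $O(\sigma)$ of $1$. Then $B(y,R')b_+$ is defined by the conditions
\[
 |gb_+^{-1}|\leq R',\qquad gb_+^{-1}a_to\in\Omega,\qquad\beta gb_-a_{-t}o\in\Omega .
\]
The points $b_+^{-1}a_to$ and $b_-a_{-t}o$ are within $O(\sigma)$ of $a_to$ and $a_{-t}o$ respectively. So if $g$ lies in exactly one of $B(y,R')b_+$ and $B(1,R)$, then either $|g|=R+O(\sigma)$, or one of $ga_to$ and $\beta ga_{-t}o$ is within $O(\sigma)$ of a wall. Thus \eqref{eq:stable} follows from \eqref{eq:wall}.

\emph{Step 3: $I\geq e^{-CR}$.} By the definition of $\Pi$, there is a point $o'\in\Omega$, in a fixed compact set, with the following property. The set $\Xi$ of those $\xi\in\partial\Hy^n$ for which the ray $[o',\xi)$ stays in $\Omega$ up to time $3L$ has visual measure at least $\Pi(3L)$ from $o'$. Since $\theta\leq\alpha^4$, Lemma~\ref{le:rankone} shows that $\Xi$ has measure at least $e^{-R/2}$ as seen from $o$. Hence $\beta^{-1}\Xi$ has measure at least $e^{-CR}$.

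For any $\xi'$, the points $\xi$ such that the geodesic $(\xi',\xi)$ stays farther than $R-1$ from $o$ form a set of measure $O(e^{-R})$. In Hopf coordinates, Haar measure has density bounded below with respect to the product of the visual measures, arc length and the Haar measure of $\SO_{n-1}$. So the set
\[
 \{g\in G\mid |g|\leq R,\ g\xi_+\in\Xi,\ \beta g\xi_-\in\Xi\}
\]
has volume at least $e^{-CR}$.

Let $g$ be in this set. Asymptotic rays approach each other exponentially fast. So $ga_to$ and $\beta ga_{-t}o$ are within $e^{CR-t}$ of the initial segments of length $3L$ of $[o',g\xi_+)$ and $[o',\beta g\xi_-)$ respectively. These segments lie in $\Omega$. By \eqref{eq:wall}, all such $g$ belong to $B(1,R)$, apart from a set of volume at most $e^{CR-t}$. As $t\geq L/3$, this proves that $I\geq e^{-CR}$.

\emph{Step 4: equidistribution.} Let $x\in U_{2\sigma}$ and $y\in U_{4\sigma}$. Then $Z_p(x,xy)$ lies between the two numbers
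\[
 \#\{g\in T_p(N)\mid gzx\in B(y,R\pm2\sigma)\}=D_p\,(\calT_pF^\pm_y)(zx),
\]
where $F_y^\pm$ is the push-forward to $\Lambda(N)\bs G$ of the indicator function of $B(y,R\pm2\sigma)$. The function $F_y^\pm$ has $L^2$-norm at most $e^{CR}$. By \eqref{eq:stable}, its mean is within $\sigma e^{CR}$ of $I/V$. We apply ($\tau_2$) for each fixed $y$, and then integrate over $y$. This gives
\[
 \iint u(x)u(y)\Bigl|\frac{Z_p(x,y)}{D_p}-\frac IV\Bigr|\,dx\,dy\leq e^{CR}\bigl(u_0^2\sigma+Q^{-\kappa}\bigr)\leq 2e^{CR}u_0^2\sigma .
\]
Both $Z_p/D_p$ and $I/V$ are at most $e^{CR}$. So the integral in \eqref{eq:key} equals
\[
 Du_0^2\bigl((I/V)^{|S|}+O(\sigma e^{CR})\bigr).
\]
Divide by \eqref{eq:oneone} and use \eqref{eq:scales}. We obtain (a) with $\mu=I/(V\,\Pi(t))$, and $\mu\geq e^{-CR}$ by Step~3.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:moments}(b)]
If $g\gamma g^{-1}\in H\beta\subset\calK_p$, then $\gamma$ fixes the neighbour $g^{-1}\mathcal V$. Hence $X_p(\gamma)\leq e^{CR}\Fix(\gamma)$, where $\Fix(\gamma)$ is the number of neighbours fixed by $\gamma$. This number depends only on $\gamma$ modulo $p^2$.

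Let $\Lambda'=\Lambda(qp^2)$, which has index at most $Q^C$ in $\Lambda$. For $\lambda\in\Lambda$, the sum of $\nu$ over $\Lambda'\lambda\beta$ is a matrix coefficient of $a_t$ on $L^2(\Lambda'\bs G)$, as in Step~1. By ($\tau_1$), \ref{ss:decay} and \eqref{eq:scales}, it equals
\[
 \frac{u_0^2}{[\Lambda:\Lambda']}+O\bigl(\sigma^{-C}e^{-\kappa_2t}\bigr)\leq\frac{2u_0^2}{[\Lambda:\Lambda']} .
\]
As $\lambda$ runs over $\Lambda'\bs\Lambda$, the element $\lambda\beta$ runs once over the reduction of $\calK_p$ modulo $p^2$. By Burnside's lemma, the mean of $\Fix^2$ over this finite group is its number of orbits on pairs of neighbours, which is at most $28$ by~\ref{ss:orbits}. Hence $\sum_\gamma\nu(\gamma)\Fix(\gamma)^2\leq56\,u_0^2$, and (b) follows.
\end{proof}

This completes the proof of Proposition~\ref{pr:conj}, and with it that of Theorem~\ref{th:main}.

\end{document}
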